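\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\fm}{\mathbf{fm}}
\newcommand{\GJ}{\mathbf{GJ}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\dom}{\triangleleft}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Proof}{\noindent{\bf Proof. }}
\newcommand{\Q}{\hfill$\square$\medskip}

\title{Symmetrisation of CW $n$-operads and Getzler--Jones cells of real configuration spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Fulton--MacPherson operad $\fm^n$ is known to be the symmetrisation of Batanin's Getzler--Jones operad, a contractible $n$-operad with one generating cell for each $n$-ordinal. For $n\ge 2$ the cells of this $n$-operad do not form a CW complex, by a counterexample of Tamarkin.

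We prove that for every $n$ the cells can be moved so that they do, without adding or subdividing any of them. The result is a contractible $n$-operad of finite CW complexes whose symmetrisation is isomorphic to the unbased Fulton--MacPherson operad. In particular, that operad has a CW decomposition, compatible with composition, with exactly the cells predicted by Getzler and Jones. The cells are the unstable manifolds of a Morse--Smale flow which acts by operad automorphisms.

We also show that the number of generating cells is the least possible, and explain why the nullary operation has to be omitted.

\medskip
2020 Math. Subj. Class. 18M75, 55P48, 55R80, 37D15
\end{abstract}

\tableofcontents

\section{Introduction}

Stasheff's associahedra \cite{St} are both the compactified configuration spaces of a line and an operad of CW complexes. Getzler and Jones \cite{GJ} proposed the same picture in every dimension. They cut the open part of the Fulton--MacPherson operad $\fm^n$ into Fox--Neuwirth cells \cite{FN} and its boundary into products of such cells, and asserted that the result is a cell complex.

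Tamarkin found that this fails for $n\ge 2$ (see \cite{Vo}). Take six points of the plane, two on each of three vertical lines. They fill a cell of dimension $6$. Now shrink the lower three points and the upper three points to two infinitesimal triples, one above the other. The limits lie in a boundary cell which again has dimension $6$. They fill only the hypersurface of that cell on which the two triples have the same ratio of horizontal gaps.

Batanin \cite{Ba} showed what survives. The cells assemble into an $n$-operad $\GJ^n$ with one generator for each $n$-ordinal. This $n$-operad is contractible, its unbased version is cellular in the sense of model categories, and its symmetrisation is $\fm^n$. However, a generator may be attached to composite cells of the same or higher dimension, and may meet them in proper subsets. So these cells give neither a complex of cellular chains nor a poset of cells.

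In this paper we remove the defect. Theorems \ref{cw}, \ref{contr} and \ref{sym} give, for every $n\ge1$, finite CW decompositions of the spaces $\fm^n_k$ with the following properties.
\begin{itemize}
\item The open cells $e_\tau$ are indexed by the same decorated trees $\tau$ as the Getzler--Jones cells, and have the same dimensions. The symmetric groups permute them, the operadic composite of two cells is a cell, and the closure of a cell is a union of cells.
\item For each $n$-ordinal $T$, the cells $e_\tau$ with $\tau$ dominated by $T$ form a contractible subcomplex $\G^n_T$. These subcomplexes form a cellular $n$-operad $\G^n$ with one generating cell for each $n$-ordinal having at least two elements.
\item The symmetrisation of $\G^n$ is isomorphic to the unbased operad $\fm^n_\circ$.
\end{itemize}
Outside an arbitrarily small neighbourhood of the boundary, the interior cells are the Fox--Neuwirth cells themselves. Cellular approximation applied to $\GJ^n_\circ$ would give only a CW operad homotopy equivalent to $\fm^n_\circ$. The point here is that the operad stays the same.

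We do not know of an earlier decomposition of this kind for any $n\ge2$. For $n=2$, Salvatore \cite{Sa} obtained a regular operadic CW decomposition, motivated by a conjecture of Kontsevich and Soibelman \cite{KS}. Its cells are indexed by trees of cacti, and the construction depends on the complex structure of the plane. Also for $n=2$, Bottman \cite{Bo} built a nonsymmetric CW operad by subdividing models of the Getzler--Jones cells, and conjectured that it is isomorphic to $\fm^2$. Markl \cite{Ma} studied a chain operad generated by the Fox--Neuwirth cells, and showed that the geometry of the compactifications models it below the dimensions in which bad cells occur. Corollary \ref{chains} gives a chain operad on these generators which is geometric in all dimensions.

The result is sharp in two respects. No cellular contractible $n$-operad has fewer generators (Proposition \ref{minimal}). Moreover, for $n\ge 2$ the cells cannot be made compatible with forgetting points if those of arity two are the usual hemispheres (Proposition \ref{based}). We do not prove that the decompositions can be chosen \emph{regular}, that is, with all closed cells embedded balls. That question remains open here.

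The proof is by Morse theory, and goes by induction on arity. The operad structure prescribes a vector field on the boundary of $\fm^n_k$. In Section \ref{sec:fn} we construct a field on the interior whose unstable manifolds are the Fox--Neuwirth cells. In Section \ref{sec:flow} we join the two fields across a thin layer and make the junction generic, by the classical method of Smale and Milnor \cite{Sm2,Mi}. The main care goes into keeping every orbit compatible with the domination order, since this is what produces the $n$-operad in Section \ref{sec:operad}. On Tamarkin's cell the effect resembles the cellular approximation of the diagonal of an associahedron \cite{MTTV}. The idea of repairing operadic compatibility inside a collar also appears in \cite{Sa}.

\medskip
\noindent{\bf Remark.} We use the terminology of \cite{Ba}. Unless stated otherwise, operads and $n$-operads are unbased and reduced: they have no nullary operations and a single unary one. All $n$-operads are pruned and $(n-1)$-terminal.

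\section{Complementary orders and Getzler--Jones decomposition}\label{sec:gj}

Write $u^0,\dots,u^{n-1}$ for the coordinates of $u\in\R^n$. We say that $u$ has \emph{type} $(p,\pm)$ if its first nonzero coordinate is $u^p$ and has the sign $\pm$. The zero vector has type $0$.

A family $(x_a)_{a\in I}$ of distinct points defines $n$ complementary orders on $I$: put $a<_pb$ when $x_b-x_a$ has type $(p,+)$. The structures which arise in this way are the \emph{total $n$-orders}. Their isomorphism classes are the \emph{$n$-ordinals}. Let $J_k$ be the set of total $n$-orders on $[k]=\{1,\dots,k\}$.

For two systems of complementary orders on the same set, write $\Xi'\dom\Xi$ ($\Xi$ \emph{dominates} $\Xi'$) if the following holds. Whenever $a<_pb$ in $\Xi$, in $\Xi'$ either $a<_rb$ with $r\ge p$, or $b<_ra$ with $r>p$. This is a partial order.

\begin{defin}
A decorated tree is a rooted tree with labelled leaves, in which every vertex $v$ has at least two incoming edges and carries a total $n$-order $T_v$ on them. We write $R_k$ for the set of decorated trees with leaves $[k]$, and identify $J_k$ with its subset of corollas.
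\end{defin}

A decorated tree defines complementary orders on its leaves: two leaves are compared at the vertex where their paths to the root meet. So the relation $\tau\dom T$ makes sense. Write $\sigma\le\tau$ if $\sigma$ is obtained from $\tau$ by replacing each vertex $v$ with a decorated tree dominated by $T_v$. Since $\sigma\le\tau$ implies $\sigma\dom\tau$, this is a partial order on $R_k$. For a corolla $T$, the relation $\sigma\le T$ means $\sigma\dom T$. The elements below a grafting $\tau\circ_i\tau'$ are exactly the graftings of elements below $\tau$ and $\tau'$.

For $|I|\ge2$, let $\Sp_I$ be the unit sphere of $E_I=\{x\in(\R^n)^I:\sum x_a=0\}$. Let $\Delta\subset\Sp_{[k]}$ be the locus where two points coincide. We abbreviate $\fm^n_k$ to $M_k$, and write $M_I$ for its copy indexed by a set $I$. Its interior is $M_k^\circ=\Sp_{[k]}\setminus\Delta$. We use the following standard facts \cite{AS,Ga,Si}.
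\begin{itemize}
\item[(F1)] $M_k$ is a compact smooth manifold with corners on which $\Sigma_k$ acts freely. The maps $q_I:M_k^\circ\to\Sp_I$, which centre and normalise the subconfiguration indexed by $I$, extend to a smooth embedding $M_k\to\prod_I\Sp_I$.
\item[(F2)] The boundary faces $F_I$ are indexed by the subsets $I$ with $2\le|I|<k$. Operadic composition is a diffeomorphism $M_{[k]/I}\times M_I\to F_I$. The open strata are the composites, along trees, of the interiors. Thus $\fm^n_\circ$ is free on the interiors as an operad in sets.
\item[(F3)] Let $r_I\ge0$ be a defining function of $F_I$. Then $|x_a-x_b|$ is the product of $\prod_{I\ni a,b}r_I$ and a smooth positive function on $M_k$.
\end{itemize}

The configurations with a given $T\in J_k$ form an open ball $\Mod_T\subset M_k^\circ$, the Fox--Neuwirth cell. We denote its dimension by $\dim T$. Composing these cells along decorated trees gives the Getzler--Jones cells $\Mod_\tau$, of dimension $\dim\tau=\sum_v\dim T_v$. Define $g:M_k\to R_k$ by $x\in\Mod_{g(x)}$. This is a map of operads.

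For a lower set $\Lambda\subset R_k$ put $X_\Lambda=g^{-1}(\Lambda)$. The subscripts $\tau$ and $<\!\tau$ will stand for the lower sets $\{\sigma\le\tau\}$ and $\{\sigma<\tau\}$.

Recall that an $n$-operad $A$ has a space $A_T$ for each nonempty $n$-ordinal $T$. It has a multiplication $\mu_\sigma:A_S\times\prod_iA_{\sigma^{-1}(i)}\to A_T$ for each surjection $\sigma:T\to S$ of $n$-ordinals. A symmetric operad $P$ gives an $n$-operad $Des_n(P)_T=P_{|T|}$, and $Sym_n$ is the left adjoint of $Des_n$. We collect what we need from \cite[Theorem 4.3, Proposition 7.1, Theorems 7.1 and 7.3]{Ba}.

\begin{theorem}[Batanin]\label{batanin}
\begin{enumerate}
\item The space $X_T$ is contractible. It consists of the $x\in M_k$ such that, whenever $a<_pb$ in $T$, the direction $u_{ab}(x)$ from $x_a$ to $x_b$ lies in the closed hemisphere $\{u^0=\dots=u^{p-1}=0,\ u^p\ge0\}$.
\item The spaces $X_T$ form a suboperad $\GJ^n_\circ$ of $Des_n(\fm^n_\circ)$. As an $n$-operad in sets, it is free on the cells $\Mod_T$.
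\item For any $n$-operad $A$, the space $Sym_n(A)_k$ is the colimit of the $A_T$, $T\in J_k$, along the maps $A_{T'}\to A_T$ defined for $T'\dom T$. The canonical map $Sym_n(\GJ^n_\circ)\to\fm^n_\circ$ is an isomorphism.
\end{enumerate}
\end{theorem}

It follows that $X_\tau=\prod_vX_{T_v}$ is compact, semialgebraic and contractible. In particular, all the $X_\Lambda$ are subcomplexes of one triangulation of $M_k$.

\section{Fox--Neuwirth cells as unstable manifolds}\label{sec:fn}

Fix $k$ and put $\Sp=\Sp_{[k]}$. We extend the Fox--Neuwirth decomposition over $\Delta$ by sorting all points of $\Sp$ according to the types of the differences $x_b-x_a$. The classes will be called the \emph{cells of $\Sp$}. Each has the form
$$C=\{x\in\Sp\cap L_C:\ \ell(x)>0\ \text{for all}\ \ell\in P_C\}.$$
Here $L_C\subset E_{[k]}$ is the linear subspace defined by the vanishing, in each difference, of the coordinates before the leading one (of all coordinates, for type $0$). The family $P_C$ has one member $x_b^p-x_a^p$ for each difference of type $(p,+)$. The cells outside $\Delta$ are the $\Mod_T$.

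\begin{lemma}\label{cells}
\begin{enumerate}
\item Suppose $z\in C$ lies in the closure of $C'\ne C$. Then $L_C\subset L_{C'}$. Each member of $P_{C'}$ is either positive at $z$ or identically zero on $L_C$, and at least one is identically zero.
\item The function $f_C=\sum_{\ell\in P_C}\log\ell$ on $C$ has compact superlevel sets. It has a unique critical point $z_C$, which is a nondegenerate maximum.
\end{enumerate}
\end{lemma}

\Proof In a limit, a difference either keeps its type, or acquires a later leading coordinate, or becomes zero. If all differences keep their types, then $C=C'$. This gives (1), and it shows that $f_C$ tends to $-\infty$ at the frontier of $C$.

By Lagrange multipliers and Euler's identity, the critical points of $f_C$ are those of the function $\sum\log\ell-\frac12|P_C|\,|x|^2$ on the convex cone over $C$. That function has negative definite Hessian, and (2) follows.
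\Q

For $C=\Mod_T$ we write $f_T$ and $z_T$. We write $z_\tau\in M_k$ for the composite of the points $z_{T_v}$ along a decorated tree $\tau$.

Around a point $z$ of a cell $C$ we use the chart
$$(y,w)\longmapsto\frac{z+y+w}{|z+y+w|},\qquad y\in L_C\cap z^\perp,\quad w\in L_C^\perp .$$
By Lemma \ref{cells}(1), membership of a point near $z$ in a given cell depends only on the ray through $w$. Finally, put $\rho(x)=\prod_{a<b}|x_a-x_b|$.

\begin{pro}\label{W}
Let $u$ be a smooth $\Sigma_k$-invariant function on $M_k$, and put $h=\log\rho+u$ on $M_k^\circ$. There is a smooth $\Sigma_k$-invariant vector field $W$ on $\Sp$, tangent to all cells, such that:
\begin{enumerate}
\item $Wf_T<0$ on $\Mod_T\setminus\{z_T\}$ for every $T\in J_k$;
\item $W=y\partial_y-w\partial_w$ near each $z_T$;
\item $Wh<0$ on $U\setminus\Delta$ for some neighbourhood $U$ of $\Delta$.
\end{enumerate}
\end{pro}

\Proof We first work near a point $z$ of a cell $C$. Put $W_z=Y-w\partial_w$, where $Y$ is the following field in the variable $y$:
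\begin{itemize}
\item $Y=0$ if $z\in\Delta$;
\item $Y=y\partial_y$ if $z=z_T$ for some $T$;
\item otherwise $Y$ is a small constant field with $Yf_C(z)<0$.
\end{itemize}
Near $z$ this field is tangent to all cells. If $z\notin\Delta$, it satisfies (1) on $C$ by Lemma \ref{cells}(2).

Let $\Mod_T\ne C$ have $z$ in its closure. By Lemma \ref{cells}(1), near $z$ we have
$$f_T=\sum_{i=1}^{j}\log\ell_i(w)+\phi(y,w),$$
where $j\ge1$, the $\ell_i$ are linear, and $\phi$ is smooth at $z$. Hence $W_zf_T=-j+W_z\phi$. This is negative near $z$, because $W_z(z)=Y(0)$ is zero or small.

Next we check (3) for $z\in\Delta$. Call the classes of coinciding points of $z$ \emph{clusters}, and let $x\to z$. If $a$ and $b$ lie in one cluster, then $x_a-x_b=(w_a-w_b)/|z+y+w|$, so $W_z\log|x_a-x_b|\to-1$. For the other pairs the limit is $0$, since $W_z(z)=0$. Therefore $W_z\log\rho$ has a limit, which is at most $-1$.

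By (F1), $u$ is a smooth function of the $q_I$. If $I$ lies in one cluster, then $q_I$ depends only on the ray through $w$, and $W_zq_I=0$. Otherwise $q_I$ extends smoothly over $z$, and $W_zq_I\to0$. Thus $W_zu\to0$, and so $W_zh<0$ near $z$.

Choose finitely many of these neighbourhoods which cover $\Sp$. We can arrange that each $z_T$ lies only in its own neighbourhood, and that those centred outside $\Delta$ have closures disjoint from $\Delta$. Patch the fields $W_z$ by a partition of unity and average over $\Sigma_k$. Tangency and the conditions (1)--(3) are convex and $\Sigma_k$-invariant, so they persist.
\Q

The flow of $W$ preserves each cell. By (1) and Lemma \ref{cells}(2), every backward orbit in $\Mod_T$ converges to $z_T$. So $\Mod_T$ is the unstable manifold of $z_T$. By (2), the stable manifold of $z_T$ is locally $\{y=0\}$. Every nearby cell contains the $y$-directions, so this stable manifold is transverse to all cells.

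\section{Morse--Smale flows on Fulton--MacPherson operad}\label{sec:flow}

All vector fields on $M_k$ will be smooth and tangent to the strata. For such a field $V$ we have $Vr_I=\lambda_Ir_I$ with $\lambda_I$ smooth. At a zero of $V$ in $F_I$, the value of $\lambda_I$ is the eigenvalue normal to $F_I$. We call a zero \emph{admissible} if it is hyperbolic and all its normal eigenvalues are negative.

To apply results about closed manifolds, consider
$$D_k=\{(x,(s_I)_I):\ x\in M_k,\ s_I\in\R,\ s_I^2=r_I(x)\}.$$
This is a closed smooth manifold, stratified by the signs of the $s_I$. Each of its strata projects diffeomorphically onto a stratum of $M_k$. The rule $\dot s_I=\frac12\lambda_Is_I$ lifts $V$ to a smooth field on $D_k$, and $M_k$ is homeomorphic to the closed invariant subset $\{s_I\ge0\text{ for all }I\}$.

An admissible zero lifts to hyperbolic zeros. The unstable manifold of such a lift lies in its stratum. Hence its stable manifold is transverse to all strata: this holds near the zero, and then everywhere by invariance. In particular, the stable set of an admissible zero meets each open stratum of $M_k$ in an immersed submanifold.

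\begin{defin}
A field on $M_k$ is Morse--Smale if it satisfies three conditions:
\begin{itemize}
\item it has finitely many zeros, all admissible;
\item every backward orbit converges to a zero;
\item inside each open stratum, the unstable manifolds are transverse to the stable ones.
\end{itemize}
\end{defin}

\begin{lemma}\label{ms}
Let $V$ be a Morse--Smale field on $M_k$.
\begin{enumerate}
\item Every forward orbit converges to a zero.
\item The unstable manifolds are the open cells of a finite CW decomposition, in which the closure of each cell is a union of cells.
\item Let $Z$ be a set of zeros such that every orbit which starts in $Z$ ends in $Z$. Then the union $A$ of their unstable manifolds is a subcomplex, the union $B$ of their stable manifolds is open, and $A\subset B$ is a weak equivalence.
\end{enumerate}
\end{lemma}

\Proof Stable manifolds in $D_k$ are transverse to the strata. So the transversality inside strata gives transversality of stable and unstable manifolds in $D_k$. In particular, the index drops strictly along an orbit joining two zeros. We work in $D_k$ and then restrict to $M_k$.

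(1) A forward limit set $\omega$ is closed and invariant, so it contains a zero. Let $z\in\omega$ be a zero of largest index. If $\omega\ne\{z\}$, the Hartman--Grobman theorem shows that $\omega$ contains a point other than $z$ on the stable manifold of $z$ (this is the Butler--McGehee lemma). The backward limit of that point is a zero in $\omega$ of larger index, a contradiction.

For the rest we quote two theorems. The first is due to Conley \cite[Chapter II]{Co}. Suppose the zeros of a flow on a compact space are numbered so that every other orbit runs from a zero to an earlier one. Then the chain recurrent set consists of the zeros. Moreover, the union of the unstable sets of any initial segment of zeros is an attractor. That is, it is compact, its basin is open, and the flow eventually carries each compact subset of the basin into any given neighbourhood of it.

The second is \cite[Theorem 1]{AM}. On a closed manifold, consider a smooth flow whose chain recurrent set consists of hyperbolic zeros with transverse stable and unstable manifolds. Then the unstable manifolds are the open cells of a CW decomposition. The closure of each is a union of cells \cite{Sm1,AM}.

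(2) Number the zeros by increasing index and apply the two theorems. The subset $M_k\subset D_k$ is a closed union of cells, hence a subcomplex.

(3) Number the lifts of the zeros in $Z$ first, and then the others, each group by increasing index. Then $A$ is an attractor with basin $B$, so it is a subcomplex and $B$ is open. Choose a neighbourhood $O\subset B$ of $A$ which deformation retracts onto $A$. The flow deforms any map of a disc and its boundary to $(B,A)$, through maps of pairs, into $O$. So all relative homotopy groups vanish.
\Q

Suppose the zeros of a Morse--Smale field are the points $z_\tau$. Then we define maps $c,b:M_k\to R_k$ by saying that the orbit of $x$ runs from $z_{c(x)}$ to $z_{b(x)}$.

\begin{theorem}\label{flow}
There are $\Sigma_k$-invariant fields $V_k$ on $M_k$, $k\ge2$, with the following properties.
\begin{itemize}
\item[(V1)] On each face $F_I=M_{[k]/I}\times M_I$, the field $V_k$ is the product of the fields of the two factors.
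\item[(V2)] $V_k$ is Morse--Smale, and its zeros are the points $z_\tau$, $\tau\in R_k$.
\item[(V3)] There is an equivariant diffeomorphism $\Phi_k$ of $M_k^\circ$ with $c\circ\Phi_k=g$. It is the identity outside a neighbourhood of $\partial M_k$, which may be prescribed in advance.
\item[(V4)] $b(x)\le g(x)$ and $b(x)\le c(x)$ for all $x\in M_k$.
\end{itemize}
\end{theorem}

\Proof For $k=2$ the boundary and $\Delta$ are empty. Take for $V_2$ the field $W$ of Proposition \ref{W}, and for $\Phi_2$ the identity. Property (V4) holds because each $X_T$ is closed and invariant.

Let $k\ge3$, and assume the theorem in smaller arities. Formula (V1) defines a field on each face, and these fields agree on intersections by associativity. The resulting flow on $\partial M_k$ is a product on each stratum. Its zeros are the $z_\tau$ with $\tau\notin J_k$. By induction its orbits converge in both directions, transversality holds in each boundary stratum, and (V4) holds on $\partial M_k$.

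\medskip
\noindent\emph{Step 1: extension from the boundary.}
In a corner chart, smooth functions on the boundary hyperplanes which agree on intersections have a common smooth extension, given by inclusion--exclusion. Using a partition of unity, extend the boundary field to a field $\xi$ on $M_k$.

Suppose a zero $z_\tau$ lies in $F_I$ and in a second face $F_{I'}$. Then $\lambda_I(z_\tau)$ is a normal eigenvalue of the product field on $F_{I'}$, so it is negative by induction. If $F_I$ is the only face through $z_\tau$, we make $\lambda_I(z_\tau)$ negative by subtracting a large multiple of $r_I\partial_{r_I}$, cut off near $z_\tau$. This does not change the field on the boundary. Finally, average over $\Sigma_k$. Now $\xi$ is invariant, and all its boundary zeros are admissible. Let $\varphi_s$ be its flow.

\medskip
\noindent\emph{Step 2: a function which decreases towards the boundary.}
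By (F3), the function $\lambda=\xi\log\rho$ extends smoothly to $M_k$. At a boundary zero we have
$$\lambda(z_\tau)=\sum_{F_I\ni z_\tau}\binom{|I|}{2}\lambda_I(z_\tau)<0 .$$
Every boundary orbit converges to such a zero. Hence $\int_0^t\lambda(\varphi_sx)\,ds\to-\infty$ for each $x\in\partial M_k$. By compactness there is $t_1$ such that, for each $x\in\partial M_k$, this integral is less than $-1$ for some $t\le t_1$. Concatenating such time intervals, we find a single $t>0$ for which the integral is negative on all of $\partial M_k$. Put
$$h=\frac1t\int_0^t\log\rho\circ\varphi_s\,ds=\log\rho+u,\qquad
u=\frac1t\int_0^t\!\!\int_0^s\lambda\circ\varphi_{s'}\,ds'\,ds .$$
The function $u$ is smooth on $M_k$ and invariant. The derivative $\xi h=\frac1t\int_0^t\lambda\circ\varphi_s\,ds$ is smooth on $M_k$ and negative on the boundary.

Set $h=-\infty$ on $\partial M_k$. The sets $\{h\le m\}$ then form a basis of compact neighbourhoods of the boundary. Let $W$ be the field which Proposition \ref{W} gives for this $u$. Choose $m_0$ so that $\xi h<0$ and $Wh<0$ on $\{-\infty<h\le m_0\}$.

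\medskip
\noindent\emph{Step 3: joining the two fields.}
Choose $m$ and $\delta>0$ with $m+\delta<m_0$. We call $\{h>m+\delta\}$ the \emph{core} and $\{m\le h\le m+\delta\}$ the \emph{layer}. The level $N=\{h=m\}$ is a closed manifold with a free $\Sigma_k$-action.

Put $V'=(1-\chi(h))W+\chi(h)\xi$. Here $\chi$ is smooth with values in $[0,1]$, equal to $1$ up to $m$ and to $0$ from $m+\delta$ on. Then $V'h<0$ on $\{-\infty<h\le m_0\}$. Consider two finite families of immersed submanifolds of $N$:
\begin{itemize}
\item the images $N_T$ of $\Mod_T\cap\{h=m+\delta\}$ under the transport along $V'$ across the layer;
\item the traces $N^\tau$ of the $\xi$-stable manifolds of the boundary zeros $z_\tau$.
\end{itemize}
Choose invariant fields $Y_1,\dots,Y_r$ on $N$ which span every tangent space; they can be lifted from $N/\Sigma_k$. Let $\gamma_a$ be the time-one map of $\sum a_iY_i$. By parametric transversality, for almost every small $a\in\R^r$, each $\gamma_a(N_T)$ is transverse to each $N^\tau$. Fix such an $a$.

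Use the orbits of $V'$ to identify the layer with $N\times[m,m+\delta]$, so that $V'=(V'h)\partial_h$. Put $\Psi(x,s)=(\gamma_{\theta(s)a}(x),s)$, where $\theta$ is smooth, equal to $1$ near $m$ and to $0$ near $m+\delta$. Let $V=(V'h)\,\Psi_*\partial_h$ in the layer, and $V=V'$ elsewhere. This field is smooth and invariant, and $Vh=V'h$. Its transport across the layer is that of $V'$ followed by $\gamma_a$.

\medskip
\noindent\emph{Step 4: properties (V1)--(V3).}
These hold for any choices made in Step 3. Property (V1) is clear. Since $Vh<0$ on $\{-\infty<h\le m_0\}$, the interior zeros lie in the core, where $V=W$. So they are the $z_T$. Every interior backward orbit enters the core and stays there. It then lies in one cell $\Mod_T$ and converges to $z_T$.

It remains to check transversality in the interior. An orbit which joins two interior zeros lies in the core, so transversality along it was shown at the end of Section \ref{sec:fn}. An orbit from $z_T$ to a boundary zero $z_\tau$ crosses $N$. There the unstable and stable manifolds have the traces $\gamma_a(N_T)$ and $N^\tau$, which are transverse. This proves (V2).

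The orbits of $W$ and the orbits of $V$ give two product structures on $\{-\infty<h\le m_0\}$. Let $\Phi_k$ send the point of level $s$ on a $W$-orbit to the point of level $s$ on the $V$-orbit through the same point of $\{h=m_0\}$. It is the identity where $h>m+\delta$, so it extends by the identity to $M_k^\circ$. It satisfies $c\circ\Phi_k=g$. Taking $m+\delta$ sufficiently negative gives (V3).

\medskip
\noindent\emph{Step 5: the choice which gives (V4).}
First carry out Step 3 with any level $m_1$, and call the result $V^1$. For $T\in J_k$, let $Z_T$ be the set of boundary zeros $z_\tau$ with $\tau\le T$. By (V4) on the boundary, an orbit which starts in $Z_T$ ends in $Z_T$. By Lemma \ref{ms}(3), the set $O_T$ of points which $V^1$ carries to $Z_T$ is open. It contains $X_T\cap\partial M_k$, again by (V4) on the boundary. On $\{h\le m_1\}$ it depends only on $\xi$.

The compact set $X_T\setminus O_T$ misses the boundary. So we can choose $m<m_1$ such that
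$$X_T\cap\{h\le m\}\subset O_T\quad\text{for all }T\in J_k .$$
As $\delta\to0$, the orbits of $V'$ cross the layer in time $O(\delta)$ and at bounded speed. Hence, for small $\delta$, every $V'$-orbit which starts at a point of $X_T$ in the layer reaches $N$ inside $O_T$. Fix such a $\delta$. By compactness, the same holds for $V$ when $a$ is small enough. Let $V_k$ be this field $V$.

We claim that $b(x)\le T$ for every $x\in X_T$. This is now clear unless $x$ lies in the core. In the core the orbit follows $W$, so it remains in the closed set $X_T$. Either it reaches the layer at a point of $X_T$, or it converges to a zero $z_{T'}\in X_T$, and then $T'\le T$. The claim follows.

Thus $b\le g$ in the interior. Finally, an orbit which starts at $z_T$ passes through $\Mod_T$, and $b$ is constant along orbits. So $b\le c$ as well.
\Q

\section{A CW version of Getzler--Jones operad}\label{sec:operad}

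Fix fields as in Theorem \ref{flow}, and put $e_\tau=c^{-1}(\tau)$. By (V1), the map $c$ is a map of operads. By (F2), the $\Phi_k$ extend uniquely to an automorphism $\Phi$ of the underlying operad in sets of $\fm^n_\circ$. It is a diffeomorphism on each open stratum, and $\Phi(\Mod_\tau)=e_\tau$. In general it is not continuous along the boundary. Lemma \ref{ms}(2) and (V1) now give the following.

\begin{theorem}\label{cw}
The sets $e_\tau$, $\tau\in R_k$, are the open cells of a finite CW decomposition of $\fm^n_k$, and $\dim e_\tau=\dim\tau$. The closure of each cell is a union of cells. The group $\Sigma_k$ permutes the cells freely, and $\circ_i$ maps $e_\tau\times e_{\tau'}$ homeomorphically onto $e_{\tau\circ_i\tau'}$.
\end{theorem}

In particular, the incidence relation of the cells makes the sets $R_k$ into an operad in posets.

For a lower set $\Lambda\subset R_k$, put $G_\Lambda=c^{-1}(\Lambda)$ and $B_\Lambda=b^{-1}(\Lambda)$. By (V4) and Lemma \ref{ms}(3), $G_\Lambda$ is a subcomplex, $B_\Lambda$ is open, and there are inclusions
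$$X_\Lambda\longrightarrow B_\Lambda\stackrel{\simeq}{\longleftarrow}G_\Lambda .$$

\begin{defin}
The $n$-operad $\G^n$ is the suboperad of $Des_n(\fm^n_\circ)$ with spaces $\G^n_T=G_T=\bigcup_{\tau\dom T}e_\tau$.
\end{defin}

This is indeed a suboperad, because $G_T=\Phi(X_T)$. For the same reason, Theorem \ref{batanin}(2) shows that $\G^n$ is free on the cells $e_T$ as an $n$-operad in sets.

\begin{theorem}\label{contr}
The $n$-operad $\G^n$ is contractible.
\end{theorem}

\Proof We use induction on $k$ and, for fixed $k$, on the order of $J_k$. Fix $T\in J_k$. For $\tau<T$, the space $G_\tau=\prod_vG_{T_v}$ is contractible by induction. Hence $X_\tau\subset B_\tau$ is a weak equivalence, both spaces being weakly contractible.

It follows that $X_\Lambda\subset B_\Lambda$ is a weak equivalence for every lower set $\Lambda$ of elements $\tau<T$. To see this, use induction on $|\Lambda|$. If $\Lambda$ is empty or has a greatest element, we are done. Otherwise $\Lambda$ is a union of two smaller lower sets. These give a cover of $X_\Lambda$ by two subcomplexes and a cover of $B_\Lambda$ by two open sets. Both covers define homotopy pushouts, so the gluing lemma applies.

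In particular, $X_{<T}\subset B_{<T}$ is a weak equivalence. Its composite with $B_{<T}\subset B_T$ factors through the contractible space $X_T$. Therefore the inclusion $G_{<T}\subset G_T$ is zero on reduced homology and trivial on fundamental groups.

Let $d=\dim T$. If $d=0$, then $T$ is $1<_{n-1}2$ up to relabelling, and $G_T$ is a point. Suppose $d\ge1$. The quotient $X_T/X_{<T}$ is the one-point compactification of $\Mod_T$, which is a $d$-sphere. Since $X_T$ is contractible, $X_{<T}$ has the homology of $S^{d-1}$. So does $G_{<T}$. By the previous paragraph, the sequences
$$0\to\widetilde H_j(G_T)\to H_j(G_T,G_{<T})\to\widetilde H_{j-1}(G_{<T})\to0$$
are exact. The middle term vanishes for $j\ne d$, because $G_T=G_{<T}\cup e_T$. For $j=d$ the second map is a surjection $\Z\to\Z$, hence an isomorphism. So $G_T$ is acyclic.

If $d\ge2$, then $G_{<T}$ is connected, and $\pi_1(G_{<T})\to\pi_1(G_T)$ is both surjective and trivial. So $G_T$ is contractible. If $d=1$, then $T$ is $1<_{n-2}2$ or $1<_{n-1}2<_{n-1}3$ up to relabelling. In both cases $G_T$ is a graph with one edge and two vertices, and it is contractible because it is acyclic.
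\Q

We call an $n$-operad \emph{cellular} if it is built from the initial one by successively attaching free cells. A free cell of arity $T$ and dimension $j$ is attached by a pushout along the map of free $n$-operads induced by $S^{j-1}\subset D^j$ in arity $T$.

\begin{theorem}\label{sym}
The $n$-operad $\G^n$ is cellular. It has exactly one generating cell for each $n$-ordinal $T$ with $|T|\ge2$, and this cell has dimension $\dim T$. The canonical map
$$Sym_n(\G^n)\longrightarrow\fm^n_\circ$$
is an isomorphism of topological operads.
\end{theorem}

\Proof Let $\G(j)$ be the suboperad generated by the $e_T$ with $\dim T\le j$. Choose a characteristic map $D^{\dim T}\to G_T$ for each $n$-ordinal $T$. If $\dim T=j$, the boundary sphere is sent to cells $e_\tau$ with $\dim\tau<j$. All of these lie in $\G(j-1)$.

Suppose we are given a map from $\G(j-1)$ to a topological $n$-operad $A$, together with extensions over these $j$-discs. By freeness in sets, the data extend uniquely to a map $\G(j)\to A$ of $n$-operads in sets. Each space of $\G(j)$ is a quotient of a finite disjoint union of products of discs. On each product the map is an operadic composite of continuous maps, so it is continuous. Thus $\G(j)$ is the required pushout. In each arity the filtration is finite, and the first assertion follows.

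By Theorem \ref{batanin}(3), $Sym_n(\G^n)_k$ is the colimit of the $G_T$, $T\in J_k$. On underlying sets, $\Phi$ identifies its map to $M_k$ with the corresponding map for $\GJ^n_\circ$, which is a bijection. A finite colimit of compact spaces is compact, and $M_k$ is Hausdorff. So the map is a homeomorphism.
\Q

\section{Cellular chains and sharpness of the results}

The first consequence is the chain model which Getzler and Jones wanted to extract from their decomposition.

\begin{cor}\label{chains}
The integral cellular chains of $\fm^n_\circ$ form a differential graded operad, quasi-isomorphic to the operad of its singular chains. As a graded operad it is free on the Fox--Neuwirth cells. The linear part of its differential is the Fox--Neuwirth differential.
\end{cor}

\Proof The operad structure and its freeness follow from Theorem \ref{cw}. The linear part is the differential of the cellular complex of $(M_k,\partial M_k)$. The map $\Phi_k$ extends to the one-point compactification of $M_k^\circ$, and identifies this complex with the Fox--Neuwirth complex.

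For the comparison with singular chains we use a standard zigzag. Take the singular $j$-chains of the $j$-skeleton whose boundary lies in the $(j-1)$-skeleton. They form a subcomplex of the singular complex which maps quasi-isomorphically to both the singular and the cellular complex. Compositions are cellular, so the shuffle map makes these subcomplexes into an operad, and both maps respect its structure.
\Q

\begin{pro}\label{minimal}
Every cellular contractible $n$-operad has, for each $n$-ordinal $T$ with $|T|\ge2$, a generating cell of arity $T$ and dimension $\dim T$.
\end{pro}

\Proof Call a surjection out of $T$ \emph{proper} if it is neither the identity nor the map to the one-element ordinal. For a pointed space $Y$, let $K(Y)$ be the $n$-operad which is $Y$ in arity $T$ and a point in all other arities, with $\mu_\sigma$ constant at the base point for every proper $\sigma:T\to S$. The functor $K$ has a left adjoint $Q$. It adds a base point to $A_T$ and collapses the images of all these $\mu_\sigma$ to it.

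Fibrations and weak equivalences of $n$-operads are defined aritywise \cite[Section 5]{Ba}, so $K$ preserves them. Hence $Q$ preserves weak equivalences between cofibrant $n$-operads. If $A$ is cellular, then $Q(A)$ is a pointed cell complex with one $j$-cell for each generating $j$-cell of arity $T$. In particular, $Q(\G^n)=S^{\dim T}$.

Let $A$ be cellular and contractible. The map from $\G^n$ to the terminal $n$-operad is a trivial fibration, so there is a map $A\to\G^n$, necessarily a weak equivalence. Thus $Q(A)\simeq S^{\dim T}$, and $Q(A)$ must have a cell of that dimension.
\Q

The isomorphism $Sym_n(\GJ^n)\cong\fm^n$ of \cite{Ba} also holds for based operads, in which points can be forgotten. If $\G^n$ were closed under forgetting points, then each $u_{ab}$ would map $e_T$ into the closed hemisphere of Theorem \ref{batanin}(1). This cannot be achieved by any choice of cells.

\begin{pro}\label{based}
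Let $n\ge2$. There are no CW decompositions of the spaces $\fm^n_k$, with cells $e_\tau$ of dimension $\dim\tau$ which compose and are permuted as in Theorem \ref{cw}, such that $e_T\subset X_T$ for all corollas $T$.
\end{pro}

\Proof Suppose such decompositions exist. The composite cells fill the boundary, so the $e_T$ partition $M_k^\circ$. The set $X_T\cap M_k^\circ$ lies in the closure of $\Mod_T$ in $\Sp$. This closure is a convex subset of the great sphere of dimension $\dim T$ which contains $\Mod_T$, and its interior in that sphere is $\Mod_T$. By invariance of domain, $e_T$ is open in the great sphere. Hence $e_T\subset\Mod_T$.

Both families partition $M_k^\circ$, so $e_T=\Mod_T$ for all $T$. Then $e_\tau=\Mod_\tau$ for all $\tau$. This contradicts Tamarkin's example, placed in the plane of the last two coordinates.
\Q

\noindent{\bf Remark.} The strongest conceivable form of Theorem \ref{cw} would ask in addition that the decomposition be regular. Our argument makes the spaces of orbits between two zeros into manifolds of the expected dimension, but it does not control their topology. We neither prove nor disprove that a regular decomposition with the Getzler--Jones cells exists for $n\ge2$.

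\end{document}
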